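# Asymptotically Stable Vortex Dynamics in Anisotropic Planar Spin Liquid Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Magnetic vortices of the Ishimori spin liquid model are studied beyond the Bogomolny limit, in the presence of spin waves and without symmetry assumptions. For smooth localized fields of any topological charge $N\ge1$ and energy below $8\pi(N+2)$, the Cauchy problem is solved by a finite superposition of dressed Hermite polynomials. Every global solution splits, in the energy norm, into $N$ vortices and a free spin wave. The vortices follow the Hermite zeroes, and their complex sizes tend to one common value. The change of this value between $t=-\infty$ and $t=+\infty$ is computed exactly, and it vanishes for even $N$. For an open dense set of data the solution is global, is stable uniformly in time, and approaches a configuration given by a pole solution of the holomorphic Burgers equation. In particular, the Belavin–Polyakov vortex is asymptotically stable.

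## 1. Introduction

Since Helmholtz and Kirchhoff, vortex theory has worked by replacing a continuous field with finitely many moving points. Kelvin and J. J. Thomson added the question of stability: an exact configuration describes the medium only if nearby states behave like it. In a planar magnet the vortices are topological. The static ones, found by Belavin and Polyakov [1], minimize the energy in their class. But the energy is scale invariant, so minimality does not prevent a vortex from shrinking to a point or spreading out.

Ishimori [2] introduced an integrable planar spin model in which vortices move, and found its rational multi-vortex solutions. Gurkan and Pashaev [3] treated it as an incompressible spin liquid. For fields saturating the Bogomolny inequality they obtained a reduction to the linear holomorphic Schrödinger equation. They described the vortices by zeroes of Hermite polynomials, by poles of the holomorphic Burgers equation, and by the complexified Calogero–Moser system. All these $N$-vortex solutions have energy exactly $8\pi N$. A typical perturbation, however small, leaves this class and emits spin waves.

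The model is gauge equivalent to the focusing Davey–Stewartson II (DS-II) equation [4], and its spectral transform was developed in [5, 6, 7]. The global results for the Cauchy problem that we know concern perturbations of the constant field [7, 8]. They reach the critical Sobolev space in the work of Bejenaru, Ionescu and Kenig [9] and of Zhang and Zhou [10]. We know of no stability or resolution theorem for this model with nonzero charge. For the isotropic planar magnet, vortex stability has been proved under equivariant symmetry [11]. For the harmonic map heat flow, the degree-one map was recently treated without symmetry [12]. On the DS-II side, the lump is known to be unstable [13].

In the present paper we remove the Bogomolny condition. We allow every energy below $8\pi(N+2)$, which is the energy of $N+1$ vortices and one antivortex. In this range we solve the Cauchy problem (Theorem 1), show that the Hermite dynamics of [3] governs every global solution at large time (Theorem 2), and prove its stability (Theorem 3).

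Several tools are borrowed. The $\bar\partial$-transform of Section 6 is the standard one [5, 7, 14], and we derive it again because we need it in the focusing case up to the threshold. The count of zeroes in Section 5 is an elementary case of the quaternionic Plücker inequality [15]. Large-time analysis of the $\bar\partial$-problem goes back to Kiselev [16] and Perry [14]. Taylor coefficients of eigenfunctions in the spectral parameter have been used to build exact higher-order lumps [17], and singular DS-II solutions were built from the linear problem by Taimanov [18].

## 2. Spin Liquid Model and Class of Fields

The unit spin field $S(x,y,t)$ and the stream function $\psi$, with $\nabla\psi\to0$ at infinity, satisfy
$$S_t+\psi_yS_x+\psi_xS_y=S\times(S_{xx}-S_{yy}),\qquad \Delta\psi=-2\,S\cdot(S_x\times S_y).\tag{1}$$
The energy is $E=\int|\nabla S|^2$ and the charge is $Q=\frac1{4\pi}\int S\cdot(S_x\times S_y)$. The reflection $y\to-y$, $\psi\to-\psi$ reverses the charge. We therefore take $Q=N\ge1$, which is the mirror image of the convention in [3].

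Put $z=x+iy$ and
$$S_1+iS_2=\frac{2\zeta}{1+|\zeta|^2},\qquad S_3=\frac{1-|\zeta|^2}{1+|\zeta|^2},\qquad \eta=\frac1\zeta.\tag{2}$$
The first equation of (1) becomes
$$\zeta_t=2i\Big[\zeta_{zz}+\zeta_{\bar z\bar z}-\frac{2\bar\zeta(\zeta_z^2+\zeta_{\bar z}^2)}{1+|\zeta|^2}-\psi_z\zeta_z+\psi_{\bar z}\zeta_{\bar z}\Big].\tag{3}$$

Let $X_N$ be the set of smooth maps $S:\mathbb C\cup\{\infty\}\to S^2$ of degree $N$ such that $S(\infty)=(0,0,-1)$ and $\eta_{\bar z}$ decreases rapidly at infinity with all its derivatives. We give it the $C^\infty$ topology of maps of the sphere. It contains the rational maps of degree $N$ with this value at infinity, and all their smooth localized deformations. A *solution* is a solution of (1) that is smooth on the sphere times a time interval and takes its values in $X_N$.

The basic polynomials of [3] are defined by
$$\theta=kz+2ik^2t,\qquad P_n(z,t)=\partial_k^ne^{\theta}\big|_{k=0}=\tau^nH_n(\xi),\qquad \xi=\frac z{2\tau}.\tag{4}$$
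Here $\tau=\sqrt{2|t|}\,e^{\mp i\pi/4}$ for $\pm t>0$, so that $\tau^2=-2it$ and $\bar\tau/\tau=\pm i$. The zeroes $h_1,\dots,h_N$ of the Hermite polynomial $H_N$ are real and simple.

We write $\partial=\partial_z$, $\bar\partial=\partial_{\bar z}$, and $\|\cdot\|$ for the $L^2$ norm. Integrals over the plane are taken with respect to area. The Cauchy transform $\mathcal Ch=(\pi z)^{-1}*h$ inverts $\bar\partial$. For a Schwartz function $h$ it is smooth on the sphere, and $z\,\mathcal Ch\to\frac1\pi\int h$ at infinity.

## 3. Spinor Representation

A spinor is a quaternion $\Psi=f+gj$, where $f,g$ are complex and $j\alpha=\bar\alpha j$ for complex $\alpha$. The operators $\partial,\bar\partial$ act from the left. Put $\rho=|\Psi|^2$, and for $\Psi\ne0$ let $[\Psi]$ be the spin with $\zeta=f/g$.

Left multiplication by a complex number does not change $[\Psi]$. Right multiplications by unit quaternions give all rotations of the sphere. The spinors $\Psi$ and $j\Psi$ form an orthogonal basis over $\mathbb C$, and $|[\Psi]-[\Psi']|\le2|\Psi-\Psi'|/|\Psi'|$.

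Let $S\in X_N$. Since its degree is $N$, there is a smooth nowhere vanishing $\tilde\Psi$ with $[\tilde\Psi]=S$ that equals $z^N(1+\eta j)$ for large $|z|$. Then $\bar\partial\tilde\Psi=\chi\tilde\Psi+\tilde qj\tilde\Psi$ with Schwartz coefficients $\chi,\tilde q$. The spinor $\Psi=e^{-\mathcal C\chi}\tilde\Psi$ satisfies $z^{-N}\Psi\to1$ and the Dirac equation
$$\bar\partial\Psi=qj\Psi,\qquad\text{that is,}\qquad f_{\bar z}=-q\bar g,\quad g_{\bar z}=q\bar f,\tag{5}$$
with a Schwartz potential $q$. We call $\Psi$ the *lift* of $S$. It is unique, because two lifts differ by an entire factor tending to $1$. The choices above can be made locally smoothly in $S$, so $\Psi$ and $q$ depend smoothly on $S$.

Conversely, let $q$ be Schwartz and let $\Psi$ be a nowhere vanishing solution of (5) with $z^{-N}\Psi\to1$. Then $\Psi-\mathcal C(qj\Psi)$ is a polynomial in $z$. Hence $[\Psi]\in X_N$, and $\Psi$ is its lift.

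From (5) we find
$$\rho_z=\bar ff_z+\bar gg_z,\qquad \rho_{z\bar z}=|\Psi_z|^2-|q|^2\rho,\qquad \eta_{\bar z}=q\rho/f^2.\tag{6}$$
With $r=|gf_z-fg_z|/\rho$, these give
$$|\nabla S|^2=8(r^2+|q|^2),\qquad S\cdot(S_x\times S_y)=4(r^2-|q|^2)=\Delta\ln\rho .$$
Therefore, up to an additive constant in $\psi$,
$$\psi=-2\ln\rho,\qquad E=8\pi N+16\|q\|^2.\tag{7}$$
So the condition $E<8\pi(N+2)$ means that $q$ belongs to
$$\mathcal B=\{q\ \text{Schwartz}:\ \|q\|^2<\pi\}.$$

## 4. Linear Evolution of the Spinor

Define
$$\mathcal M\Psi=2i\big[\partial^2\Psi+A\Psi+q_{\bar z}j\Psi-qj\partial\Psi\big],\qquad A=2\partial\,\mathcal C|q|^2.\tag{8}$$
Let $\Psi(z,t)$ satisfy (5) with a potential $q(z,t)$. Using $\bar\partial j=j\partial$, $\partial(j\Psi)=-\bar q\Psi$ and $(\bar\partial-qj)i=i(\bar\partial+qj)$, we obtain
$$(\bar\partial-qj)(\Psi_t-\mathcal M\Psi)=\big(q_t-2i[q_{zz}+q_{\bar z\bar z}+(A+\bar A)q]\big)j\Psi.\tag{9}$$
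The right side vanishes when $q$ solves the DS-II equation
$$q_t=2i[q_{zz}+q_{\bar z\bar z}+(A+\bar A)q].\tag{10}$$

We claim that *a smooth curve $S(t)$ in $X_N$ solves (1) if and only if its lift satisfies*
$$\Psi_t=\mathcal M\Psi,\tag{11}$$
*and that then (10) holds.*

Equations (5) and (11) are invariant under constant right multiplications, and (1) is invariant under rotations. So we may test (3) at a point where $f=0$. At such a point
$$\zeta_t=\frac{f_t}g,\quad \psi_z=-\frac{2g_z}g,\quad \zeta_{zz}-\psi_z\zeta_z=\frac{f_{zz}}g,\quad \zeta_{\bar z\bar z}+\psi_{\bar z}\zeta_{\bar z}=\frac{-q_{\bar z}\bar g+q\overline{g_z}}g .$$
Thus (3) is exactly the $f$-component of (11). In invariant form, (1) is equivalent to $\Psi_t-\mathcal M\Psi=\nu\Psi$ with a complex function $\nu$.

In that case the left side of (9) is $\nu_{\bar z}\Psi+(\nu-\bar\nu)qj\Psi$, so $\nu_{\bar z}=0$. The normalization of the lift and $A=O(|z|^{-2})$ give $\nu\to0$ at infinity. Hence $\nu=0$, and (9) gives (10).

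## 5. Zeroes of Spinors

Let $q\in\mathcal B$. We show first:

**(Z)** *If a solution of (5) is $O(|z|^n)$ at infinity, $n\ge-1$, and has $n+1$ distinct zeroes, then it vanishes identically. In particular, a solution tending to zero at infinity is zero.*

By (6) and $|\rho_z|\le|\Psi||\Psi_z|$, we have $\partial\bar\partial\ln(\rho+\delta)\ge-|q|^2$ for every $\delta>0$. So $\ln\rho+L$ is subharmonic or identically $-\infty$, where $L=\frac2\pi\ln|z|*|q|^2$. If $z_0,\dots,z_n$ are zeroes, then
$$\ln\rho+L-2\sum_{l=0}^n\ln|z-z_l|$$
is bounded above near them, so it has the same property. At infinity it is at most $2(\|q\|^2/\pi-1)\ln|z|+O(1)$, which tends to $-\infty$. The maximum principle gives $\rho\equiv0$. A solution tending to zero equals $\mathcal C(qj\Psi)=O(1/|z|)$, which is the case $n=-1$.

Now consider the real-linear operator $T_ph=\mathcal C(pjh)$ on bounded continuous spinors. It satisfies
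$$|T_ph(z)|\le C(1+|z|)^{-1}\,\|(1+|z|)^3p\|_\infty\|h\|_\infty .$$
The same two norms control the modulus of continuity of $T_ph$, so $T_p$ is compact. By (Z) and the Fredholm alternative, $I-T_p$ is invertible for $p\in\mathcal B$. Moreover,
$$\|(I-T_{p'})^{-1}\|\le C\quad\text{for all }\ p'=p\,e^{i\,\mathrm{Im}(\kappa_1z+\kappa_2z^2)},\quad \kappa_1,\kappa_2\in\mathbb C.\tag{12}$$

Suppose (12) fails. Then there are potentials $p'_n$ of this form and $h_n$ with $\|h_n\|_\infty=1$ and $(I-T_{p'_n})h_n\to0$. The family $T_{p_n'}h_n$ is precompact, so along a subsequence $h_n\to h\ne0$ uniformly. Along a further subsequence the parameters either converge or tend to infinity. In the second case $p'_n\to0$ weakly, by the dispersive estimate if $\kappa_2\to\infty$ and by the Riemann–Lebesgue lemma if $\kappa_2$ stays bounded. In both cases $h=T_{p''}h$ for some $p''\in\mathcal B$, a contradiction.

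By the Neumann series, the constant in (12) is locally uniform in $p$. The same is then true of all constants in Sections 6 and 8.

## 6. Spectral Transform

For $q\in\mathcal B$ and $k\in\mathbb C$ put $e_k=e^{\bar k\bar z-kz}$ and
$$m=m_1+m_2j=(I-T_{qe_k})^{-1}1 .$$
Then $e^{kz}m$ solves (5). Write it as $u+jv$ with $u=ae^{kz}$ and $v=be^{kz}$. Thus $a=m_1$, $b=e_k\bar m_2$, and
$$a_{\bar z}=-qb,\qquad (\partial+k)b=\bar qa.\tag{13}$$
The spectral data are
$$s(k)=(\mathcal Rq)(k)=\frac1\pi\int\bar q\,a\,\bar e_k\,d^2z=\lim_{z\to\infty}\bar z\,\bar m_2.\tag{14}$$

*Regularity.* By (12), $m-1$ and all its $k$-derivatives are $O((1+|z|)^{-1})$ uniformly in $k$. So all derivatives of $s$ are bounded.

Next differentiate (13) in $z,\bar z$. The derivatives $(a',b')$ tend to zero at infinity and solve (13) with added terms $F_1,F_2$, which are Schwartz functions times lower derivatives. Hence
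$$(I-T_{qe_k})(a'+e_k\bar b'j)=\mathcal C(F_1+e_k\bar F_2j).$$
By induction, all $z,\bar z$-derivatives of $a,b$ are bounded uniformly in $k$. Integration by parts in (14) shows that $s$ decreases rapidly, and interpolation shows that $s$ is Schwartz. The same interpolation shows that $\mathcal R$ is continuous in the Schwartz topology and maps smooth curves to smooth curves.

Finally, $kb=\bar qa-b_z$ and $a=1-\mathcal C(qb)$. So, as $k\to\infty$,
$$kb=\bar q+O(1/|k|),\qquad k(a-1)=-\mathcal C|q|^2+O(1/|k|),\tag{15}$$
and these expansions may be differentiated in $z,\bar z$.

*The equation in $k$.* Put $U=u_{\bar k}+s\bar v$ and $V=v_{\bar k}-s\bar u$. Then $U+jV$ solves (5), and
$$e^{-kz}U=\partial_{\bar k}m_1+sm_2,\qquad e^{-\bar k\bar z}V=\partial_{\bar k}\bar m_2+\bar z\bar m_2-s\bar m_1 .$$
Both expressions tend to zero as $z\to\infty$. Applying (Z) with the potential $qe_k$ to $e^{-kz}(U+jV)$, we get
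$$u_{\bar k}=-s\bar v,\qquad v_{\bar k}=s\bar u.\tag{16}$$
Equivalently, $a+bj$ solves the Dirac equation in the variable $k$ with potential $se_k$. By (15) it tends to $1$ as $k\to\infty$.

*Inversion.* Write this equation in integral form and compare the coefficients of $1/k$ with (15). This gives
$$\mathcal C|q|^2=\frac1\pi\int s\,m_2\,d^2k,\qquad q=\frac1\pi\int\bar s\,a\,\bar e_k\,d^2k.\tag{17}$$
Multiply the first formula by $z$ and let $z\to\infty$. Dominated convergence gives $\|s\|=\|q\|$, so $s\in\mathcal B$. Since $e_k$ is symmetric in $z$ and $k$, the second formula says that $\mathcal Rs=q$. Thus $\mathcal R$ is an involution of $\mathcal B$.

*Time dependence.* Fix $s\in\mathcal B$ and put $q(t)=\mathcal R\big(s\,e^{-2it(k^2+\bar k^2)}\big)$. With $a,b$ belonging to $q(t)$, define
$$\Phi(z,t,k)=u+jv,\qquad u=ae^\theta,\quad v=be^\theta .$$
Then $\Phi$ solves (5), and it solves (16) with the time-independent $s$. As a function of $k$, the spinor $a+bj$ equals $(I-T_p)^{-1}1$ with $p=se^{\bar\theta-\theta}$.

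We check that $\Phi$ also solves (11). With $k=k_1+ik_2$, equation (16) reads $\frac12(\Phi_{k_1}+\Phi_{k_2}i)=\Phi js$. It contains only right multiplications, so $\Phi_t-\mathcal M\Phi=U+jV$ satisfies it too. By (8) and (13),
$$e^{-\theta}U=a_t-2i[a_{zz}+2ka_z+Aa-q_{\bar z}b+qb_{\bar z}],$$
$$e^{-\theta}V=b_t+2i[b_{zz}+b_{\bar z\bar z}+\bar Ab-2\bar qa_z].$$
As $k\to\infty$ we have $a_t,b_t\to0$ by the integral equation in $k$, and $2ka_z\to-A$ by (15). So both expressions tend to zero, and (Z) in the variable $k$ gives $U=V=0$. By (9), $q(t)$ solves (10).

## 7. Dressed Hermite Polynomials and the Cauchy Problem

In analogy with (4), define
$$\Phi_n(z,t)=u_n+jv_n,\qquad u_n=\partial_k^nu\big|_{k=0},\quad v_n=\partial_k^nv\big|_{k=0}.\tag{18}$$
For $s=0$ these are the polynomials $P_n$. Equations (5) and (11) are complex linear in $(u,v)$, so every $\Phi_n$ solves both. The bounds on $m$ give $\Phi_n=z^n+O(|z|^{n-1})$, locally uniformly in $t$. By (Z), $\Phi_0$ has no zeroes.

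Fix $t$. If a solution $\Psi$ of (5) is $O(|z|^n)$, then $\Psi-\mathcal C(qj\Psi)$ is a polynomial of degree at most $n$. So $\Psi-\Phi_nc=O(|z|^{n-1})$ for a unique quaternion $c$. Repeating this and ending with (Z), we expand $\Psi$ uniquely in $\Phi_0,\dots,\Phi_n$.

Now let $S_0\in X_N$ have $E<8\pi(N+2)$, with lift $\Psi_0$ and potential $q_0$. Take $s=\mathcal Rq_0$ and expand $\Psi_0$ at $t=0$. The coefficients $c_n$ depend continuously on $S_0$. Keeping them constant, put
$$\Psi(z,t)=\Phi_N(z,t)+\sum_{n=0}^{N-1}\Phi_n(z,t)\,c_n.\tag{19}$$
This spinor is smooth for all $z,t$. By Sections 3 and 4, $[\Psi]$ is a solution as long as $\Psi$ has no zeroes.

It is the only solution. Indeed, the potential of any other one solves (10) with the same initial value. The operator $\partial\mathcal C$ is bounded on $L^2$, so the difference of two Schwartz solutions of (10) satisfies $\frac d{dt}\|q-q'\|^2\le C\|q-q'\|^2$, and they coincide. The lift is then of the form (19) with coefficients $c_n(t)$. Equation (11) gives $\sum\Phi_n\dot c_n=0$, so the coefficients are constant.

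Suppose that $\Psi$ first acquires a zero at time $T$. By (Z) it then has at most $N$ zeroes. If $\|\nabla S(t_n)\|_\infty$ were bounded along some $t_n\to T$, then $\Delta\ln\rho$ would be bounded. The maximum principle on a large disc would bound $\ln\rho$ from below, which is impossible. We have proved the following.

**Theorem 1.** *Let $S_0\in X_N$ and $E(S_0)<8\pi(N+2)$. The unique maximal solution with this datum is $S=[\Psi]$, with $\Psi$ given by (19), on the largest interval around $t=0$ on which $\Psi$ has no zeroes. Its energy is $8\pi N+16\|s\|^2$. At a finite endpoint $\|\nabla S\|_\infty\to\infty$, and $S$ converges smoothly away from at most $N$ points.*

## 8. Dressed Polynomials at Large Time

From now on $|t|$ is large, and
$$\varepsilon=\frac{\ln|t|}{|t|},\qquad R=|z|+|t|^{1/2}.$$
All estimates in this section are uniform in $z$.

With $\omega=\tau k-\xi$ we have $\theta=\xi^2-\omega^2$. Consider
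$$G(\omega)=e^{\omega^2}\int_\omega^{\bar\omega}e^{-\sigma^2}d\sigma,\qquad G_{\bar\omega}=e^{\omega^2-\bar\omega^2}.$$
On the vertical segment, $|e^{\omega^2-\sigma^2}|=e^{(\mathrm{Im}\,\sigma)^2-(\mathrm{Im}\,\omega)^2}$, so $|G|\le C/(1+|\mathrm{Im}\,\omega|)$. For $|\mathrm{Re}\,\omega|\ge1$, one integration by parts gives $|G|\le C/|\mathrm{Re}\,\omega|$. Hence $B=\bar\tau^{-1}e^{\bar\xi^2-\xi^2}G(\omega)$ satisfies
$$B_{\bar k}=e^{\bar\theta-\theta},\qquad |B|\le\frac{C}{|t|\,(|k-k_0|+|t|^{-1/2})},\qquad k_0=\frac{iz}{4t}.\tag{20}$$
For a rapidly decreasing function $\phi$ it follows that
$$\int|\phi B|\le\frac C{|t|},\qquad \int|\phi||B|^2\le\frac{C\varepsilon}{|t|},\qquad \int\frac{|\phi B|(k')}{|k-k'|}\,d^2k'\le C\varepsilon.\tag{21}$$

Let $p=se^{\bar\theta-\theta}$. In the variable $k$ we have $T_p1=[sB-\mathcal C(s_{\bar k}B)]j$. By (21), $(I-T_p)(1+sBj)=1+O(\varepsilon)$. Then (12) gives, uniformly in $k$,
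$$a=1+O(\varepsilon),\qquad b=sB+O(\varepsilon).\tag{22}$$

*The potential.* By (17), $q=\frac1\pi\int\bar s\,a\,e^{\theta-\bar\theta}d^2k$. Let $q_{\rm lin}$ be the same integral with $a=1$. Replacing $(z,t)$ by $(-z,-t)$ in $B$ gives a function $B'$ with $B'_{\bar k}=e^{\theta-\bar\theta}$, which obeys the bound in (20). Integration by parts gives
$$q_{\rm lin}=-\frac1\pi\int B'\,\partial_{\bar k}\bar s,\qquad q-q_{\rm lin}=-\frac1\pi\int B'\big[(a-1)\partial_{\bar k}\bar s-\bar s\,p\,\bar b\big].$$
Therefore
$$|q|\le C/|t|,\qquad |q-q_{\rm lin}|\le C\varepsilon/|t|,\qquad |\nabla q|\le C.\tag{23}$$
The last bound holds because differentiation in $z,\bar z$ only multiplies $p$ by $-k$ or $\bar k$. By (12), the first $z,\bar z$-derivatives of $a$ are therefore bounded.

*Derivatives at $k=0$.* On the disc $|k|\le1/R$ we have $|\theta|\le3$. Put
$$v^0=s(0)Be^\theta,\qquad U=u-e^\theta,\qquad V=v-v^0 .$$
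By (20) and (22), $U,V=O(\varepsilon)$ on this disc. In the variable $\kappa=Rk$, equation (16) gives
$$U_{\bar\kappa}+R^{-1}s\bar V=-R^{-1}s\,\overline{v^0},\qquad V_{\bar\kappa}-R^{-1}s\bar U=R^{-1}(s-s(0))e^{\bar\theta}.$$
We have $v^0=O(|t|^{-1/2})$ and $v^0_{\bar\kappa}=R^{-1}s(0)e^{\bar\theta}$. By interior estimates for $\bar\partial$, all $\kappa$-derivatives of $v^0$ are $O(|t|^{-1/2})$ on a smaller disc. So both right sides are $O(1/|t|)$ there with all derivatives, while the coefficients on the left are bounded with all derivatives. Interior estimates for this system give
$$\partial_k^nU\big|_{k=0},\ \partial_k^nV\big|_{k=0}=O(\varepsilon R^n).$$

The derivatives of $v^0$ are explicit. Since $v^0=s(0)\bar\tau^{-1}e^{\bar\xi^2}\int_\omega^{\bar\omega}e^{-\sigma^2}d\sigma$, we have $v^0_k=-s(0)(\tau/\bar\tau)e^{\bar\xi^2-\xi^2}e^\theta$. Thus $v_0=O(|t|^{-1/2})$, and
$$u_n=P_n+O(\varepsilon R^n)\quad(n\ge0),\qquad v_n=-s(0)\frac\tau{\bar\tau}\,e^{\bar\xi^2-\xi^2}P_{n-1}+O(\varepsilon R^n)\quad(n\ge1).\tag{24}$$

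## 9. Magnetic Vortices at Large Time

Write $c_{N-1}=\alpha+\beta j$ and define
$$z_*=-\frac\alpha N,\qquad \lambda^\pm=\frac{\beta-(\pm i)^N\,\overline{s(0)}}N,\qquad P=P_N(z-z_*,t).\tag{25}$$
We substitute (24) into (19), using $|P_n|\le CR^n$ and $R\ge|t|^{1/2}$. As $t\to\pm\infty$,
$$f=P_N+\alpha P_{N-1}+O(\varepsilon R^N),$$
$$g=\tau^{N-1}\Big[\beta H_{N-1}(\xi)-(\pm i)^N\overline{s(0)}\,e^{\xi^2-\bar\xi^2}H_{N-1}(\bar\xi)\Big]+O(\varepsilon R^N).$$
For real $\xi$ the bracket equals $N\lambda^\pm H_{N-1}(\xi)$. Since the Hermite zeroes are real, the wave acts on all $N$ vortices in the same way.

Let $d$ be the smaller of $1$ and the distance from $(z-z_*)/2\tau$ to the set $\{h_l\}$. If $d<1$, then $\xi$ is bounded and lies within $d+O(|t|^{-1/2})$ of some $h_l$. If $d=1$, we use only that $g$ and $P_z$ are $O(|t|^{-1/2}R^N)$. In both cases
$$f=P+O(\varepsilon R^N),\qquad g=\lambda^\pm P_z+O\big((\varepsilon+|t|^{-1/2}d)R^N\big),\qquad |P|\ge c\,d\,R^N.\tag{26}$$

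*The limiting configuration.* Suppose $\lambda^\pm\ne0$. The spinor $\Psi^\pm=P+\lambda^\pm P_zj$ solves (5) and (11) with $q=0$. It defines an exact solution $S^\pm$ for $\pm t>0$, with
$$\frac1{\zeta^\pm}=\lambda^\pm\frac{P_z}P=\sum_{l=1}^N\frac{\lambda^\pm}{z-z_*-2\tau h_l}.\tag{27}$$
Up to a constant factor, this is the pole solution of the holomorphic Burgers equation found in [3]. Its poles obey $\dot z_l=-4i\sum_{n\ne l}(z_l-z_n)^{-1}$.

The zeroes of $H_N$ are simple, so $|\Psi^\pm|\ge c(d+|t|^{-1/2})R^N$. By (26), $\Psi$ has no zeroes for large $\pm t$, and
$$\|[\Psi(t)]-S^\pm(t)\|_\infty\le C|t|^{-1/2}\ln|t|.\tag{28}$$

*Positions and sizes.* Now let $\lambda^\pm$ be arbitrary. By (26), the rescaled spinor $\hat\Psi(\xi)=\tau^{-N}\Psi(2\tau\xi,t)$ tends to $H_N(\xi)$ locally uniformly. It solves (5) in the variable $\xi$, with a potential $\hat q$ that by (23) satisfies $|\hat q|\le C|t|^{-1/2}$ and $|\nabla\hat q|\le C|t|$. Interpolation gives $\|\hat q\|_{C^{1/6}}\le C|t|^{-1/4}$.

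Interior estimates first bound $\hat\Psi$ locally in $C^{1/6}$. Then Schauder estimates for $\bar\partial(\hat\Psi-H_N)=\hat qj\hat\Psi$ give $\hat\Psi\to H_N$ locally in $C^1$. Hence $f$ has exactly one zero near each point $z_*+2\tau h_l$. By (26), every zero of $f$ has $d=O(\varepsilon)$. So there are exactly $N$ zeroes,
$$z_l(t)=z_*+2\tau h_l+O(|t|^{-1/2}\ln|t|).\tag{29}$$

Assume that the solution exists for all $\pm t\ge0$, so that $g(z_l)\ne0$. The complex size of the $l$-th vortex is $\lambda_l(t)=1/\zeta_z(z_l)=g(z_l)/f_z(z_l)$. Its modulus is the core radius and its argument is the orientation. The $C^1$ convergence and (26) give
$$f_z(z_l)=\tau^{N-1}\big(NH_{N-1}(h_l)+o(1)\big),\qquad g(z_l)=\tau^{N-1}\big(N\lambda^\pm H_{N-1}(h_l)+o(1)\big).$$
Thus $\lambda_l(t)\to\lambda^\pm$ for every $l$.

Let $\Sigma(t)$ be the holomorphic configuration of degree $N$ given by
$$\eta_\Sigma=\sum_{l=1}^N\frac{\lambda_l(t)}{z-z_l(t)}.\tag{30}$$
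Fix a small $\delta>0$. On the disc $|z-z_l|\le\delta|t|^{1/2}$, for large $|t|$, the $C^1$ convergence gives
$$f=f_z(z_l)(z-z_l)(1+O(\delta)),\qquad g=g(z_l)+O\big(\delta|f_z(z_l)||z-z_l|\big).$$
So $\eta=(1+O(\delta))\eta_\Sigma+O(\delta)$ on this disc, and the two spins differ by $O(\delta)$. Outside the $N$ discs, both $\eta$ and $\eta_\Sigma$ are $O(\delta^{-1}|t|^{-1/2})$. Therefore $\|S-\Sigma\|_\infty\to0$.

## 10. Vortex – Spin Wave Decomposition

Linearizing (1) at the vacuum gives $w_t=2i(w_{zz}+w_{\bar z\bar z})$ for $w=S_1-iS_2$. We take the solution
$$w=-\frac2\pi\int\frac1{\bar k}\Big(-\frac{\bar k}k\Big)^N\,\overline{s(k)}\;e^{\theta-\bar\theta}\,d^2k,\qquad W=(\mathrm{Re}\,w,-\mathrm{Im}\,w,0).\tag{31}$$
By Plancherel's theorem, $\|\nabla W\|^2=4\|w_{\bar z}\|^2=16\|s\|^2=E-8\pi N$.

Put $D=S-\Sigma$. The map $\Sigma$ is harmonic, so $|\Delta\Sigma|=|\nabla\Sigma|^2$, and its energy is $8\pi N$. Integration by parts gives
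$$\big|\,\|\nabla D\|^2-(E-8\pi N)\big|=2\Big|\int D\cdot\Delta\Sigma\Big|\le16\pi N\|D\|_\infty.\tag{32}$$
Hence $\|\nabla D\|^2\to\|\nabla W\|^2$. To prove $\|\nabla(D-W)\|\to0$, it remains to show that
$$\int\nabla D\cdot\nabla W=4\,\mathrm{Re}\int\bar\partial(D_1-iD_2)\,\overline{w_{\bar z}}$$
has the same limit.

We use the standard asymptotics of the free flow. For $h\in L^2$,
$$\frac1\pi\int h\,e^{\theta-\bar\theta}d^2k=\frac{e^{\xi^2-\bar\xi^2}}{4|t|}\,h(k_0)+o(1)\quad\text{in }L^2(d^2z).\tag{33}$$
This is stationary phase for Schwartz $h$, and it extends to $L^2$ because both sides are isometries. Since $-\bar k_0/k_0=\bar z/z$, it gives
$$w_{\bar z}=2(\bar z/z)^Nq_{\rm lin}+o(1)\quad\text{in }L^2 .$$
It also shows that, for large $|t|$, the $L^2$ norm of $w_{\bar z}$ outside $\Omega=\{\delta|t|\le|z|\le|t|/\delta\}$ is as small as we wish once $\delta$ is small.

On $\Omega$, (26) shows that $\eta\to0$ and $\rho/f^2=(\bar z/z)^N+o(1)$ uniformly. We have
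$$\bar\partial(S_1-iS_2)=2\eta_{\bar z}+O(|\eta|^2|\nabla S|),$$
and the same formula holds for $\Sigma$ with $\bar\partial\eta_\Sigma=0$. By (6) and the boundedness of the energy,
$$\bar\partial(D_1-iD_2)=2(\bar z/z)^Nq+o(1)\quad\text{in }L^2(\Omega).$$
By (23), $\|q-q_{\rm lin}\|_{L^2(\Omega)}=O(\varepsilon)$. So $\bar\partial(D_1-iD_2)-w_{\bar z}\to0$ in $L^2(\Omega)$. Letting first $|t|\to\infty$ and then $\delta\to0$ gives the required limit.

The argument used only that $\Sigma$ is holomorphic of degree $N$ and that $\|S-\Sigma\|_\infty\to0$. By (28) it applies to $S^\pm$ as well. We have obtained the main result.

**Theorem 2.** *Let $S$ be a solution of charge $N$ with $E<8\pi(N+2)$ that exists for all $t\ge0$ (upper signs) or for all $t\le0$ (lower signs). Define $z_*$ and $\lambda^\pm$ by (25), and $W$ by (31). Then, as $t\to\pm\infty$:*

*(a) The spin points up at exactly $N$ points. They follow the Hermite law (29), and all the sizes $\lambda_l(t)$ tend to $\lambda^\pm$.*

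*(b) With $\Sigma$ given by (30),*
$$\|S-\Sigma\|_\infty+\|\nabla(S-\Sigma-W)\|_{L^2}\to0 .$$

*(c) If $\lambda^\pm\ne0$, then (b) also holds with $\Sigma$ replaced by the exact solution (27), and the rate in the uniform norm is (28).*

*For a solution global in both directions, the centre $z_*$ and the wave $W$ are the same at both ends, and*
$$\lambda^+-\lambda^-=\begin{cases}0,&N\text{ even},\\[2pt] -2i^N\,\overline{s(0)}/N,&N\text{ odd}.\end{cases}\tag{34}$$

## 11. Stability of Vortex Configurations

Let $\mathcal G$ be the set of data in $X_N$ with $E<8\pi(N+2)$ whose solution is global and has $\lambda^+\lambda^-\ne0$.

Fix $s$ and $c_1,\dots,c_{N-1}$. The spinor (19) vanishes at $(z,t)$ only if
$$c_0=-\Phi_0^{-1}\Big(\Phi_N+\sum_{n=1}^{N-1}\Phi_nc_n\Big)(z,t).$$
These values form a smooth image of $\mathbb R^3$ in the four-dimensional space of quaternions, so they have measure zero. The condition $\lambda^+\lambda^-=0$ also defines a null set of coefficients. Hence, for every $s\in\mathcal B$, almost every choice of $c_0,\dots,c_{N-1}$ gives a datum in $\mathcal G$. A small change of the coefficients is a small change in $X_N$, so $\mathcal G$ is dense.

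Now let $S_0\in\mathcal G$ and $S_0'\to S_0$ in $X_N$. Then $s'\to s$ in the Schwartz topology and $c_n'\to c_n$. Thus $z_*'\to z_*$ and $\lambda'^\pm\to\lambda^\pm$.

The constants in (26) and (28) are locally uniform in these data. So, for $T$ large and all $S_0'$ in a fixed neighbourhood of $S_0$, the spinor $\Psi'$ has no zeroes for $|t|\ge T$, and (28) holds there with one constant. For these times we also have
$$|\Psi'^\pm-\Psi^\pm|\le C\big(|z_*'-z_*|+|\lambda'^\pm-\lambda^\pm|\big)R^{N-1},\qquad |\Psi^\pm|\ge cR^{N-1}.$$

For $|t|\le T$ we have $|\Psi|\ge c_T(1+|z|)^N$, and $(1+|z|)^{-N}(\Psi'-\Psi)\to0$ uniformly. Hence $\Psi'$ eventually has no zeroes at all, and
$$\limsup_{S_0'\to S_0}\ \sup_t\|S'(t)-S(t)\|_\infty\le CT^{-1/2}\ln T .$$
Since $T$ is arbitrary, the left side is zero. If $S$ saturates the Bogomolny inequality, then (32) with $D=S'-S$ also controls the energy norm.

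**Theorem 3.** *The set $\mathcal G$ is open and dense in $\{S_0\in X_N:\ E<8\pi(N+2)\}$. If $S_0\in\mathcal G$ and $S_0'\to S_0$, then the solutions $S'$ are eventually global and obey Theorem 2(c). Their parameters $z_*',\lambda'^\pm,s'$ converge to those of $S$, and*
$$\sup_{t\in\mathbb R}\|S'(t)-S(t)\|_\infty\to0 .$$
*If $E(S_0)=8\pi N$, then also $\sup_{t\in\mathbb R}\|\nabla(S'(t)-S(t))\|_{L^2}\to0$.*

## 12. Particular Cases

1) For $s=0$, formula (19) gives $\zeta=f/g$ with polynomials satisfying $if_t+2f_{zz}=0$ and $ig_t+2g_{zz}=0$. These are Ishimori's rational solutions [2]. Such a solution belongs to $\mathcal G$ exactly when $\deg g=N-1$ and $f,g$ have no common zero at any real time. All these solutions are asymptotically stable in the sense of Theorems 2 and 3.

2) For $N=1$, every Belavin–Polyakov vortex $\zeta=(z-z_0)/\lambda$ belongs to $\mathcal G$. A perturbed vortex exists for all time and converges to a nearby static vortex plus a free wave. Its size changes by $\lambda^+-\lambda^-=-2i\,\overline{s(0)}$.

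3) The polynomial solutions of [3] have constant $g$. For $N\ge2$ this means $\lambda^\pm=0$, and their cores shrink like $|t|^{-(N-1)/2}$. Their law of motion survives every perturbation in our class that has a global solution. The shrinking does not: arbitrarily close data lie in $\mathcal G$ and have cores of nonzero limiting size.

4) For even $N$, by (34), the cores of a global solution collapse as $t\to+\infty$ if and only if they collapse as $t\to-\infty$. For odd $N\ge3$, take any $s\in\mathcal B$ with $s(0)\ne0$, put $\beta=i^N\overline{s(0)}$, and choose $c_0$ outside the null set of Section 11. The solution is global, with $\lambda^-\ne0$ and $\lambda^+=0$. So a wave of arbitrarily small energy can make all the incoming vortices collapse in infinite time.

## 13. Conclusions

The Hermite vortex dynamics of [3] was found for fields of minimal energy. We have shown that it describes the large-time behaviour of every global solution in $X_N$ with energy below $8\pi(N+2)$. The linear structure survives because the Hermite polynomials can be dressed by the spin wave. The limiting sizes depend on the spectral data only through the number $s(0)$, and the generic limit is given by the pole solution (27) of the holomorphic Burgers equation.

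Two questions remain open here. Our fields are smooth and holomorphic to infinite order at infinity. Since $s(0)$ is not defined for a general $s\in L^2$, we make no claim about limiting sizes in the full energy space. Also, for $E\ge8\pi(N+2)$ the count of zeroes in Section 5 no longer applies, and vortex–antivortex pairs may have to be included in the decomposition.
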